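# The essential spectral gap of generic Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Pollicott–Ruelle resonances of an Anosov flow govern the decay of its correlations. For a generic flow with potential $V$ and unstable expansion rate $J$, the upper limit of their real parts at high frequency has been conjectured to be half the topological pressure of $2(V-J)$. We prove this for almost every smooth time change of any transitive Anosov flow, in any dimension. Almost every such time change is exponentially mixing, so exponential mixing is $C^\infty$ dense among transitive Anosov flows. When the unstable bundle is orientable, the zeta function satisfies an asymptotic Riemann hypothesis, which is sharp. The proof treats the transfer operator at high frequency as a multiplicative cascade with complex weights.

## 1. Introduction

### 1.1. Foreword about resonances and the essential spectral gap

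Let $X$ generate a smooth Anosov flow on a compact manifold, and let $V$ be a smooth real function. The resolvent
$$R(s)=\int_0^\infty e^{-st}e^{t(X+V)}\,dt,$$
viewed as an operator from smooth functions to distributions, extends meromorphically to $\mathbb C$ [4, 10, 11]. Its poles are the Pollicott–Ruelle resonances. The essential spectral gap is measured by
$$\alpha=\inf\{a\in\mathbb R:\ \text{only finitely many resonances satisfy }\operatorname{Re}s>a\}.$$

Let $P$ denote the topological pressure and $J$ the expansion rate of unstable volume. One always has $\alpha\le P(V-J)$, with equality for suspensions with constant roof. This bound ignores all cancellation between orbits. If the phases carried by different orbits were independent, their contributions would add in square mean, and one would find
$$\alpha=\tfrac12P\big(2(V-J)\big).\tag{1.1}$$

The conjecture that (1.1) holds for generic hyperbolic systems is stated by Faure and Weich [13], and goes back to Dolgopyat and Pollicott [8]. Its analogue for convex cocompact hyperbolic surfaces is the conjecture of Jakobson and Naud [19]. For the dynamical zeta function, it says that the rightmost zeros and poles of large height approach the line $\operatorname{Re}s=h_{\rm top}/2$.

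### 1.2. Some methods that locate resonances

Upper bounds on $\alpha$ have been obtained as follows.

(a) Dolgopyat's method [6] gives some gap, and exponential mixing. It has been extended to contact flows [22], to certain open sets of flows [5], and to all mixing smooth Anosov flows in dimension three [28].

(b) Microlocal methods give explicit gaps for contact flows [27, 12]. These agree with (1.1) in special cases, such as geodesic flows in constant curvature, but not in general.

(c) Perturbation of the roof function gives an explicit gap for generic suspensions of angle-multiplying maps [26]. It also gives exponential mixing for generic Hölder suspensions of subshifts [7]. For generic smooth hyperbolic flows in arbitrary dimension, it gives superpolynomial mixing [7, 14].

(d) For open partially expanding maps, Faure and Weich [13] control the interference between orbits up to a fixed multiple of the logarithm of the frequency. Their bound is in general weaker than (1.1).

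Lower bounds come from trace formulas. Jin and Zworski [21] proved that, for each $\beta<1$, the number of resonances up to height $R$ in a sufficiently wide strip is not $O(R^\beta)$; see also [20]. For analytic suspensions and circle extensions, Naud ([21, Appendix], [24]) obtained explicit lower bounds by multiples of $P(-2J)$, with a factor larger than $1/2$.

Random roof functions and second moments of traces were used by Naud [24] and by Gossart [16]. Gossart proves a central limit theorem for the traces of a partially expanding map at frequency $\xi$. It holds up to time $c\log\xi$, where $c$ decreases as the roof becomes smoother. To reach (1.1), one needs the time $K\log\xi$ for every $K$.

### 1.3. Results for random time changes

We fix a transitive Anosov flow and change its speed by a random $C^\infty$ function. Almost surely:

- every half-plane strictly to the right of the conjectured line contains finitely many resonances, and the resolvent grows polynomially there (Theorem 2.1);
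- the flow is exponentially mixing (Theorem 2.2);
- the equality (1.1) holds (Theorem 2.3);
- the corresponding statement holds for the zeta function (Theorem 2.4).

To our knowledge, neither inequality in (1.1) was known for generic Anosov flows, even in dimension three. Nor was the density of exponential mixing known in higher dimension.

The guiding idea comes from the work of Barral, Jin and Mandelbrot [1] on complex multiplicative cascades. There, each word $w$ of length $n$ carries a product $Q(w)$ of independent complex weights. In the regime of [1, Theorems 2.5(4) and 2.6], the sum $\sum_wQ(w)$ has the exponential size of $(\mathbb E\sum_w|Q(w)|^2)^{1/2}$. Thus the positive cascade of squared moduli governs the complex one. Uniform upper bounds follow in [1] from moments and the Borel–Cantelli lemma, and lower bounds from comparing the second moment with a higher one. We follow this scheme, with orbit segments as words and $\exp\int(V-J-s\tau)$ as weights, where $\tau$ is the time change.

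The obstacle is that a cascade has fresh randomness at every node. At frequency $\xi$, a smooth random function offers only $\xi^{o(1)}$ effective parameters, whereas the number of orbit segments is an arbitrarily large power of $\xi$. These parameters still suffice to decorrelate two segments, unless each lies in a thin neighborhood of the other. Moreover, a thin neighborhood of one segment contains only $\xi^{o(1)}$ distinguishable segments. The moments are therefore bounded by those of a cascade, up to a factor $\xi^{o(1)}$. This counting plays the role that bicycle-freeness plays in the trace method for random signings of graphs [23].

### 1.4. Organization of the paper

Section 2 constructs the random time change, states the theorems, and lists the published results that we use. Section 3 proves the upper bound and exponential mixing. Section 4 proves the lower bounds.

### 1.5. Definitions

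Throughout, $M$ is a closed connected Riemannian manifold of dimension $n$. The $C^\infty$ vector field $X$ generates a transitive Anosov flow $\varphi_t$ with unstable bundle $E^u$. For a function $g$ on $M$, put
$$g_t(x)=\int_0^tg(\varphi_rx)\,dr,\qquad d_t(x,y)=\max_{0\le r\le t}d(\varphi_rx,\varphi_ry).$$
The Hölder function $J$ is defined by $e^{J_t(x)}=|\det d\varphi_t|_{E^u(x)}|$. The pressure $P$ refers to $\varphi_t$.

An orbit segment $I=\varphi_{[0,t]}x$ has length $t$ and carries the measure $\mu_I(g)=g_t(x)$. Closed orbits $\gamma$ include the iterates of primitive ones. We write $\ell_\gamma$ for the length of $\gamma$, $m_\gamma$ for its number of turns, $\mu_\gamma$ for its measure, and $\mathcal P_\gamma$ for its linearized Poincaré map.

Sobolev spaces are denoted by $H^r$. The notation $O(\Xi^{-\infty})$ means $O(\Xi^{-p})$ for every $p$. We fix $\theta\in C_c^\infty((-1,1))$ with $0\le\theta\le1$ and $\theta=1$ on $[-1/2,1/2]$.

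## 2. Construction of the random time change and main results

### 2.1. Construction

Let $(e_j)_{j\ge1}$ be an orthonormal basis of real Laplace eigenfunctions on $M$, ordered by increasing eigenvalue. Let $(c_j)$ satisfy
$$c_j=O(j^{-p})\ \text{ for every }p,\qquad c_j\ge\exp\big(-C(1+\log j)^{3/2}\big).\tag{2.1}$$
Given any real $\tau_0\in C^\infty(M)$ and independent standard Gaussian variables $\omega_j$, set
$$\tau=\tau_0+\sum_{j\ge1}c_j\omega_je_j .$$
The series converges almost surely in $C^\infty(M)$, and its law has full support. In the statements below, *almost surely* means almost surely on the event $\{\min\tau>0\}$.

On this event, $X/\tau$ generates a transitive Anosov flow $\varphi^\tau_t$. It has the same orbits and Poincaré maps as $\varphi_t$, and the period of $\gamma$ becomes $T_\gamma=\mu_\gamma(\tau)$.

Let $\mathbf X$ be a first-order differential operator on a smooth Hermitian vector bundle over $M$, with $\mathbf X(fu)=(Xf)u+f\mathbf Xu$ for functions $f$ and sections $u$. Let $V$ be a real Hölder function such that
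$$|e^{t\mathbf X}u(x)|\le Ce^{V_t(x)}|u(\varphi_tx)|\qquad(t\ge0).\tag{2.2}$$
Two cases matter here.

- *Scalar case.* Here $\mathbf X=X+V$, with $V$ real and smooth.
- *Case of forms.* Here $\mathbf X$ is the Lie derivative on the $k$-forms $u$ with $\iota_Xu=0$. Then (2.2) holds with $V=J$.

The generator after the time change is $\mathbf A=\tau^{-1}\mathbf X$. In the scalar case, $\mathbf A=X/\tau+V/\tau$, so each orbit keeps its weight. In the case of forms, $\mathbf A$ is the Lie derivative along $X/\tau$. The resonances of $\mathbf A$ are the poles of $R(s)=(s-\mathbf A)^{-1}$.

Define $\sigma(\tau)$ as the unique real number such that
$$P\big(2V-2J-2\sigma(\tau)\tau\big)=0.\tag{2.3}$$
By Abramov's formula, $2\sigma(\tau)$ is the pressure of $2(V-J)/\tau$ for $\varphi^\tau_t$. Hence $\sigma(\tau)$ is the right-hand side of (1.1) for the time-changed system.

### 2.2. Resonance-free region and mixing

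**Theorem 2.1** (Upper bound). *Almost surely, for every $\sigma_0>\sigma(\tau)$, the operator $\mathbf A$ has finitely many resonances in $\{\operatorname{Re}s\ge\sigma_0\}$. Moreover, there are $r,C>0$, depending on $\tau$ and $\sigma_0$, such that*
$$\|R(s)\|_{H^r\to H^{-r}}\le|\operatorname{Im}s|^C\qquad\text{for }\operatorname{Re}s\ge\sigma_0,\ |\operatorname{Im}s|\ge C.$$

**Theorem 2.2** (Exponential mixing). *Consider the scalar case with $V=0$, and let $\mathfrak m$ be the SRB measure of $\varphi_t^\tau$. Then $\sigma(\tau)<0$, and almost surely the following hold.*

(1) *Suppose that $\sigma_0\in(\sigma(\tau),0)$ is not the real part of a resonance. For $u,v\in C^\infty(M)$ there are polynomials $p_s$ such that, as $t\to\infty$,*
$$\int(u\circ\varphi^\tau_t)\,v\,d\mathfrak m=\sum_{\operatorname{Re}s>\sigma_0}p_s(t)e^{st}+O(e^{\sigma_0t}).$$
*The sum runs over finitely many resonances.*

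(2) *There are $c,C,r>0$ such that, for all $u,v\in C^\infty(M)$ and $t\ge0$,*
$$\Big|\int(u\circ\varphi^\tau_t)\,v\,d\mathfrak m-\mathfrak m(u)\mathfrak m(v)\Big|\le Ce^{-ct}\|u\|_{C^r}\|v\|_{C^r}.$$

### 2.3. Exact value of the gap

**Theorem 2.3** (Scalar case). *Almost surely, for all $\varepsilon>0$ and $\beta<1$, the number of resonances of $(X+V)/\tau$ in*
$$\{|\operatorname{Re}s-\sigma(\tau)|<\varepsilon,\ |\operatorname{Im}s|\le R\}$$
*is not $O(R^\beta)$ as $R\to\infty$. Together with Theorem 2.1, this gives $\alpha=\sigma(\tau)$, which is* (1.1).

Let $h_{\rm top}$ be the topological entropy of $\varphi^\tau_t$. The zeta function
$$\zeta_\tau(s)=\prod_{\gamma\ \rm primitive}(1-e^{-sT_\gamma})^{-1}$$
is meromorphic in $\mathbb C$ [15, 10].

**Theorem 2.4** (Asymptotic Riemann hypothesis). *Suppose that $E^u$ is orientable. Almost surely, for all $\varepsilon>0$ and $\beta<1$:*

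(1) *$\zeta_\tau$ has finitely many zeros and poles in $\{\operatorname{Re}s\ge h_{\rm top}/2+\varepsilon\}$;*

(2) *the total number of its zeros and poles in $\{|\operatorname{Re}s-h_{\rm top}/2|<\varepsilon,\ |\operatorname{Im}s|\le R\}$ is not $O(R^\beta)$.*

**Remark 2.1.** (1) Since $\tau_0$ is arbitrary, these properties are prevalent among smooth time changes, in the sense of [17]. Since the law of $\tau$ has full support, they hold for some $\tau$ arbitrarily close to $1$. Thus exponentially mixing flows are $C^\infty$ dense among transitive Anosov flows. Likewise, (1.1) holds for a $C^\infty$ dense set of pairs $(X,V)$.

(2) We do not prove that these properties are open or residual, or that every mixing Anosov flow mixes exponentially. We do not treat open systems. The proof needs infinitely many parameters, so it does not apply to the conjecture of [19].

(3) A complex cascade also has a frozen phase, in which a moment of order less than $2$ sets the growth rate [1, Theorem 2.5(1) and (2)]. No such phase occurs here. This agrees with the fact that $P(pg)/p$ is nonincreasing in $p>0$.

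### 2.4. Known results used in the proofs

Facts A and B hold for every smooth $\tau>0$. The references use $e^{-t\mathbf A}$ and the parameter $\lambda=is$, so we apply them to the reversed flow. They are written in [10] for forms and in [21] for functions. For potentials and general bundles, see [9, 20].

**Fact A** ([10, Section 3, Propositions 3.1–3.4], with the finite-rank absorbing operator of [21]). Let $a>0$. There are $r\ge n$ and a Hilbert space $\mathcal H$, with $H^r\subset\mathcal H\subset H^{-r}$, having the following properties.

1. The operator $s-\mathbf A$, with domain $\{u\in\mathcal H:\mathbf Au\in\mathcal H\}$, has an inverse $R(s)$ that is meromorphic in $\operatorname{Re}s>-a$. For $\operatorname{Re}s$ large, $R(s)=\int_0^\infty e^{-st}e^{t\mathbf A}dt$.
2. For small $h>0$, the space $\mathcal H$ has an equivalent norm $\|\cdot\|_h$. For this norm, both embeddings above are $O(h^{-r})$, and multiplication by a given smooth function is $O(1)$.
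3. Let $\Delta\ge0$ be a Laplacian on the bundle. Put $Q=h^{-1}\chi(h^2\Delta)$, for a suitable $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$. Then $\widetilde R(s)=(s-\mathbf A+Q)^{-1}$ exists and is $O(1)$ for $\|\cdot\|_h$ in the region
$$-a\le\operatorname{Re}s\le h^{-1},\qquad|\operatorname{Im}s|\le h^{-1/2}.$$

**Fact B** (Local trace formula; [21, Theorem 1], [20], with the counting bound of [11]). Let $a>0$, and count resonances with multiplicity. Let $\mathcal M_\gamma$ be the action of $e^{\ell_\gamma\mathbf X}$ on a fiber over $\gamma$. There is an integer $q$ such that $\sum_{\operatorname{Re}s>-a}(1+|s|)^{-q}<\infty$ and, for $T\ge2$ and $f\in C_c^\infty((T-1,T+1))$,
$$\sum_\gamma\frac{T_\gamma\operatorname{tr}\mathcal M_\gamma}{m_\gamma|\det(I-\mathcal P_\gamma)|}f(T_\gamma)=\sum_{\operatorname{Re}s>-a}\int f(t)e^{st}dt+O\big(e^{(1-a)T}\|f\|_{C^q}\big).\tag{2.4}$$

**Fact C** ([2, 3, 25]). There is $\delta>0$ with the following properties, where $g$ denotes any real Hölder function.

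1. If $d_t(x,y)\le\delta$, then $|g_t(x)-g_t(y)|\le C_g$. Also, $\int_{\{y:\,d_t(x,y)\le\delta\}}e^{J_t(y)}dy\le C$ for all $x$ and $t\ge0$.
2. Let $\gamma,\gamma'$ be closed orbits of length at most $t$, with $|\ell_\gamma-\ell_{\gamma'}|\le\delta$. If $d_t(x,y)\le\delta$ for some $x\in\gamma$ and $y\in\gamma'$, then $\gamma=\gamma'$.
3. The series $\sum_\gamma e^{\mu_\gamma(g)}$ converges if $P(g)<0$ and diverges if $P(g)>0$. In particular, the number of closed orbits grows at most exponentially with the length.

Cover $M$ by the $d_t$-balls of radius $\delta$ around a maximal $\delta$-separated set. Fact C(1) and the definition of pressure then give
$$\sup_{t\ge0}\int_Me^{g_t+J_t}\,dx<\infty\qquad\text{if }P(g)<0.\tag{2.5}$$

## 3. Proofs of Theorems 2.1 and 2.2

We first localize $\tau$. Let $\|\cdot\|_*$ be a multiple of the $H^n$ norm that dominates the supremum norm. Fix a countable set of smooth positive functions that is $\|\cdot\|_*$-dense among all such functions. A *cell* is a pair $(\bar\tau,\varepsilon)$, where $\bar\tau$ belongs to this set and $\varepsilon\in(0,\frac12\min\bar\tau)$ is rational. Its cutoff is the random variable
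$$\Psi=\theta\big(\|\tau-\bar\tau\|_*^2/\varepsilon^2\big).$$
If $\Psi\ne0$, then $\|\tau-\bar\tau\|_\infty\le\varepsilon$ and $\tau>0$. Conversely, for any smooth $\tau>0$ and any small rational $\varepsilon$, some cell $(\bar\tau,\varepsilon)$ has $\Psi=1$. There are countably many cells.

To a large frequency $\Xi$ we attach
$$\rho=\exp\big(-(\log\Xi)^{3/5}\big),\qquad\mathcal N=\exp\big((\log\Xi)^{1/2}\big).$$
Both are $\Xi^{o(1)}$, and $\rho\mathcal N\to0$. Two compact subsets of $M$ are called *close* if their Hausdorff distance is at most $\rho$, and *far* otherwise.

The next three lemmas replace the independence of the weights in a cascade. In them, $A\ge1$ is fixed and $\Xi$ is large enough depending on $A$. A segment or closed orbit is *admissible* if its length lies in $[1/A,A\log\Xi]$. The proofs are given at the end of the section.

**Lemma 3.1.** *Let $U$ be the closed $\rho$-neighborhood of a union of at most two admissible segments.*

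(1) *For $t\le A\log\Xi$, the set $\{y:\varphi_{[0,t]}y\subset U\}$ is covered by at most $\mathcal N$ sets of $d_t$-diameter at most $\delta$.*

(2) *The set $U$ contains at most $\mathcal N$ admissible closed orbits.*

**Lemma 3.2.** *Let $\nu=\sum_i\xi_i(\mu_{I_i}-\mu_{I_i'})$ be a sum of one or two terms, with admissible segments and $\xi_i\in[\rho\Xi,2\Xi]$. If $\bigcup_iI_i$ and $\bigcup_iI_i'$ are far, then $c_j|\nu(e_j)|\ge\Xi^{3/4}$ for some $j$.*

**Lemma 3.3.** *Fix a cell. Let $\Phi=\Theta(\mu_{I_1}(\tau),\dots,\mu_{I_4}(\tau))$, where the segments are admissible and $\Theta$ is smooth. Suppose that, whenever $\Psi\neq0$, the derivatives of $\Theta$ of each order $p\ge0$ at this point are bounded by $C_p\Xi^A$. If a finite real measure $\nu$ satisfies $c_j|\nu(e_j)|\ge\Xi^{1/4}$ for some $j$, then*
$$\mathbb E\big[\Psi\Phi e^{-i\nu(\tau)}\big]=O(\Xi^{-\infty}),$$
*uniformly in $\nu$ and in the segments.*

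### 3.1. Proof of Theorem 2.1

Define the operators
$$U_s(t)u=e^{-s\tau_t}\,e^{t\mathbf X}u,\qquad S_T(s)=\int_0^TU_s(t)\,dt,$$
which are entire in $s$. In the integral defining $R(s)u(x)$, we change the time variable to $\tau_t(x)$. This gives
$$R(s)u=\int_0^\infty U_s(t)(\tau u)\,dt\qquad\text{for }\operatorname{Re}s\text{ large}.\tag{3.1}$$
We first bound the truncated integral $S_T(s)$.

**Proposition 3.1.** *Almost surely, the following holds for all $\sigma_2>\sigma(\tau)$ and all integers $B>\sigma_2$ and $K\ge1$. For every integer $k$ with $|k|$ large enough,*
$$\|S_{K\log|k|}(s)\|_{H^{2n}\to H^{-2n}}\le|k|\qquad\text{whenever }\sigma_2\le\operatorname{Re}s\le B,\ |\operatorname{Im}s-k|\le2.$$

*Proof.* Fix $B$, $K$, a cell, and rationals $\sigma_1<\sigma_2$ such that
$$P(g)<0,\qquad\text{where }g=2V-2J-2\sigma_1\bar\tau+2|\sigma_1|\varepsilon.\tag{3.2}$$
It suffices to prove the conclusion almost surely on $\{\Psi=1\}$. Indeed, there are countably many such choices. Moreover, the pressure is Lipschitz for the supremum norm. So, given $\tau$ and $\sigma_1>\sigma(\tau)$, condition (3.2) holds for every cell with $\Psi=1$ and $\varepsilon$ small.

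Put $\Xi=|k|$ and $T=K\log\Xi$. Let $s$ lie in the rectangle
$$\sigma_1\le\operatorname{Re}s\le B+1,\qquad|\operatorname{Im}s-k|\le3.\tag{3.3}$$
Let $u,v$ be nonrandom continuous sections bounded by $1$. We claim that
$$\mathbb E\big[\Psi\,|\langle U_s(t)u,v\rangle|^2\big]\le C\mathcal N\qquad(0\le t\le T).\tag{3.4}$$
This is clear for $t\le1$. For $t\ge1$, by (2.2), the left-hand side is at most
$$C\iint e^{V_t(x)+V_t(y)}\,\Big|\mathbb E\big[\Psi e^{-s\tau_t(x)-\bar s\tau_t(y)}\big]\Big|\,dx\,dy.$$
Write $I_x=\varphi_{[0,t]}x$, and take $A$ large in terms of the fixed data.

Suppose first that $I_x$ and $I_y$ are far. Apply Lemmas 3.2 and 3.3 with
$$\nu=(\operatorname{Im}s)(\mu_{I_x}-\mu_{I_y}),\qquad\Phi=e^{-(\operatorname{Re}s)(\tau_t(x)+\tau_t(y))},$$
exchanging $x$ and $y$ in Lemma 3.2 if $k<0$. The expectation is $O(\Xi^{-\infty})$. Since $e^{V_t}\le\Xi^C$, the far pairs contribute $O(\Xi^{-\infty})$ in total.

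For the close pairs, we bound the integrand by $b(x)b(y)$, where
$$b=\exp\big(V_t-\sigma_1\bar\tau_t+|\sigma_1|\varepsilon t\big).$$
This uses $\tau>0$ and $\|\tau-\bar\tau\|_\infty\le\varepsilon$ on $\{\Psi\ne0\}$. We have
$$2b(x)b(y)\le b(x)^2e^{J_t(y)-J_t(x)}+b(y)^2e^{J_t(x)-J_t(y)},$$
and closeness is a symmetric relation. Hence the close pairs contribute at most
$$C\int b(x)^2e^{-J_t(x)}\Big(\int_{\{y:\ I_y\text{ close to }I_x\}}e^{J_t(y)}dy\Big)dx.$$
The inner integral is at most $C\mathcal N$, by Lemma 3.1(1) and Fact C(1). Also $b^2e^{-J_t}=e^{g_t+J_t}$. Thus (2.5) and (3.2) give (3.4).

Let $(u_i)$ be an orthonormal basis of $H^{2n}$ made of eigensections of $\Delta$, in increasing order. Weyl's law and the embedding $H^n\subset C^0$ give $\|u_i\|_\infty\le C/i$. Put
$$\mathcal S(s)=\sum_{i,j}|\langle S_T(s)u_i,u_j\rangle|^2.$$
This function is subharmonic and dominates $\|S_T(s)\|^2_{H^{2n}\to H^{-2n}}$. By (3.4), $\mathbb E[\Psi\mathcal S(s)]\le CT^2\mathcal N$ on the rectangle (3.3).

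The supremum of $\mathcal S$ over the rectangle in the proposition is at most a constant times its integral over (3.3). So the probability that $\Psi=1$ and this supremum exceeds $k^2$ is at most $|k|^{-2+o(1)}$. The Borel–Cantelli lemma concludes the proof. $\square$

The rest of the proof of Theorem 2.1 is deterministic. It rests on the fact that the bound in Proposition 3.1 does not depend on $K$.

Fix $\tau$ satisfying that proposition, and let $\sigma(\tau)<\sigma_2<\sigma_0$. Apply Fact A with $a>|\sigma_2|$. Choose an integer $B>\max(\sigma_0,0)$ so large that, for $\operatorname{Re}s\ge B$, formula (3.1) holds and
$$\|U_s(t)\|_{C^0\to C^0}\le Ce^{-t}.\tag{3.5}$$

For $|k|$ large, put
$$h=(|k|+3)^{-2},\qquad T=K\log|k|,\qquad\Omega_k=[\sigma_2,B]+i[k-2,k+2].$$
Let $\Pi$ be the spectral projection of $\Delta$ on $[0,h^{-2}]$, so that $Q=Q\Pi=\Pi Q$. Its range is finite dimensional. On that range, any two Sobolev norms are comparable up to a power of $h$. We equip it with the $L^2$ norm and consider on it the operators
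$$F(s)=\Pi R(s)Q,\qquad\widetilde F(s)=\Pi\widetilde R(s)Q,\qquad F_T(s)=\Pi S_T(s)\tau Q.$$
The resolvent identities
$$R=\widetilde R+RQ\widetilde R=\widetilde R+\widetilde RQR\tag{3.6}$$
show that $(I+F)(I-\widetilde F)=I$. They also give the meromorphic identity
$$R=\widetilde R+\widetilde RQ(I-\widetilde F)^{-1}\Pi\widetilde R.\tag{3.7}$$

Now consider
$$G(s)=(I+F_T(s))(I-\widetilde F(s))-I,$$
which is holomorphic near $\Omega_k$. By Fact A and Proposition 3.1, there is $C_1$, independent of $K$, such that for $|k|$ large
$$\|F_T(s)\|+\|G(s)\|\le|k|^{C_1}\qquad(s\in\Omega_k).$$
On the right side of $\Omega_k$ we have $G=(F_T-F)(I-\widetilde F)$. By (3.1) and (3.5), after enlarging $C_1$ independently of $K$, we get $\|G\|\le|k|^{C_1-K}$ on that side.

Let $\Omega_k'=[\sigma_0,B]+i[k-1,k+1]$. Seen from any point of $\Omega_k'$, the right side of $\Omega_k$ has harmonic measure at least some $c>0$, independent of $k$ and $K$. Since $\log\|G\|$ is subharmonic,
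$$\|G(s)\|\le|k|^{C_1-cK}\qquad(s\in\Omega_k').$$

Choose $K>C_1/c$. Then $\|G\|\le1/2$ on $\Omega_k'$ for $|k|$ large. So the matrix $I-\widetilde F$ is invertible there, and its inverse has norm at most $2\|I+F_T\|$. By (3.7), $R(s)$ has no pole in $\Omega_k'$, and
$$\|R(s)u\|_h\le|k|^{C_2}\|u\|_h\qquad(s\in\Omega_k',\ u\in\mathcal H).\tag{3.8}$$

The half-plane $\operatorname{Re}s\ge B$ is covered by (3.1) and (3.5). What remains of $\{\operatorname{Re}s\ge\sigma_0\}$ is bounded, so it contains finitely many poles. With Fact A(2), this proves the theorem. $\square$

### 3.2. Proof of Theorem 2.2

We have $P(-J)=0$ [3], and $\int J\,d\mu$ is bounded below by a positive constant over invariant probability measures $\mu$. Hence $P(-2J)<0$, that is, $\sigma(\tau)<0$. We keep the notation of Section 3.1.

(1) Let $w$ be continuous. For $\operatorname{Re}s>0$, analytic continuation gives
$$R(s)w=\int_0^\infty e^{-st}\,w\circ\varphi_t^\tau\,dt.$$
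The time averages of $w$ converge to $\mathfrak m(w)$ Lebesgue almost everywhere [3]. Therefore $sR(s)w\to\mathfrak m(w)$ as a distribution when $s\downarrow0$.

Apply the first identity of (3.6) to $w\in H^r$, multiply by $s$, and let $s\downarrow0$. Since $Q$ has finite rank and smooth range, we obtain
$$\mathfrak m(w)=\mathfrak m\big(Q\widetilde R(0)w\big).$$
The right-hand side defines a linear functional $\mathfrak m_h$ on $\mathcal H$, whose norm for $\|\cdot\|_h$ is $O(h^{-C})$.

For $\operatorname{Re}s$ large, $R(s)u\in H^r$. So the Laplace transform of $t\mapsto\mathfrak m(v\cdot u\circ\varphi_t^\tau)$ equals
$$L_{u,v}(s)=\mathfrak m_h\big(vR(s)u\big).$$
This formula continues $L_{u,v}$ meromorphically to $\operatorname{Re}s>-a$, with poles among the resonances. The continuation does not depend on $h$. Choosing $h$ as in (3.8), we find
$$L_{u,v}(s)=O(|\operatorname{Im}s|^{C_3})\qquad(\sigma_0\le\operatorname{Re}s\le B,\ |\operatorname{Im}s|\to\infty),$$
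where $C_3$ does not depend on $u$ and $v$.

Put $z=\sigma_0-1$, and take an integer $p>C_3+1$. Then
$$L_{u,v}(s)=\sum_{i=0}^{p-1}\frac{\mathfrak m\big(v(\mathbf A-z)^iu\big)}{(s-z)^{i+1}}+\frac{L_{(\mathbf A-z)^pu,\,v}(s)}{(s-z)^p}.$$
The finite sum is the Laplace transform of a polynomial times $e^{zt}$. The last term is integrable on the lines $\operatorname{Re}s=B$ and $\operatorname{Re}s=\sigma_0$, and tends to $0$ at infinity between them. We invert it on the first line and move the contour to the second. The residues give the stated expansion.

(2) Let $\gamma,\gamma'$ be distinct primitive closed orbits. For each rational $\lambda$, the measure $\mu_\gamma-\lambda\mu_{\gamma'}$ is nonzero, so $T_\gamma-\lambda T_{\gamma'}$ is a nondegenerate Gaussian variable. Hence $T_\gamma/T_{\gamma'}$ is almost surely irrational. The flow $\varphi^\tau_t$ is then topologically mixing, and $\mathfrak m$ is mixing [2, 3].

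Consequently, the sum of the terms with $\operatorname{Re}s\ge0$ in (1) converges to $\mathfrak m(u)\mathfrak m(v)$. An exponential polynomial with such exponents can converge only if it is constant. The other terms are $O(e^{-ct})$, where $c>0$ does not depend on $u$ and $v$. The Banach–Steinhaus theorem for bilinear forms on $C^\infty(M)$ makes this bound uniform in some $C^r$ norm. $\square$

### 3.3. Proofs of Lemmas 3.1, 3.2 and 3.3

*Proof of Lemma 3.1.* Choose $\Lambda>0$ such that $\varphi_r$ is $e^{\Lambda r}$-Lipschitz for $r\ge0$, and put
$$L=\frac{\log(1/\rho)}{2\Lambda}.$$
Mark $O(\log\Xi)$ points $z_i$ on the given segments, so that every point of these segments has the form $\varphi_{r'}z_i$ with $|r'|\le\delta/(4\|X\|_\infty)$. If $y\in U$, then for some $i$,
$$d(\varphi_ry,\varphi_rz_i)\le\rho e^{\Lambda L}+\delta/4\le\delta/2\qquad(0\le r\le L).$$

Suppose that $\varphi_{[0,t]}y\subset U$. Record such an index $i$ for each of the points $\varphi_{lL}y$, where $l$ is an integer with $0\le l\le t/L$. Two points with the same record are at $d_t$-distance at most $\delta$. Since $t/L=O((\log\Xi)^{2/5})$, the number of records is at most
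$$\exp\big(O((\log\Xi)^{2/5}\log\log\Xi)\big).$$
This proves (1).

For (2), choose one point on each closed orbit and take $t=A\log\Xi$. By Fact C(2), the orbit is determined by the record of this point together with $\lfloor\ell_\gamma/\delta\rfloor$. This multiplies the count by $O(\log\Xi)$, so it stays below $\mathcal N$. $\square$

*Proof of Lemma 3.2.* By symmetry, we may assume that some point $x\in\bigcup_iI_i$ is at distance more than $\rho$ from $\bigcup_iI_i'$. Take a smooth function $f$ with $0\le f\le1$, supported in $B(x,\rho)$, equal to $1$ on $B(x,\rho/2)$, and satisfying $\|f\|_{H^{4n}}\le C\rho^{-4n}$. The segment through $x$ spends a time at least $c\rho$ in $B(x,\rho/2)$. Therefore
$$\sum_j\langle f,e_j\rangle\,\nu(e_j)=\nu(f)\ge c\rho^2\Xi.$$

Weyl's law and the Sobolev embedding give
$$\|e_j\|_\infty\le Cj,\qquad|\nu(e_j)|\le Cj\,\Xi\log\Xi,\qquad|\langle f,e_j\rangle|\le C\rho^{-4n}j^{-4}.$$
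Put $j_0=\lceil\rho^{-2n-2}\rceil$. The terms with $j>j_0$ contribute $O(\rho^4\Xi\log\Xi)$, which is $o(\rho^2\Xi)$. Since also $|\langle f,e_j\rangle|\le C$, some $j\le j_0$ satisfies $|\nu(e_j)|\ge c\rho^2\Xi/j_0$. For this $j$, (2.1) yields
$$c_j|\nu(e_j)|\ge\Xi\exp\big(-C(\log\Xi)^{9/10}\big)\ge\Xi^{3/4}.\qquad\square$$

*Proof of Lemma 3.3.* Condition on all the Gaussian variables except $\omega_j$. The phase $\nu(\tau)$ is then affine in $\omega_j$, with slope $c_j\nu(e_j)$.

By (2.1), $c_j\|e_j\|_*$ is bounded uniformly in $j$. So each derivative of $\Psi$ in $\omega_j$ is uniformly bounded, and $c_j|\mu_{I_i}(e_j)|\le C\log\Xi$. The $p$th derivative of $\Psi\Phi$ in $\omega_j$ is therefore $O(\Xi^A(\log\Xi)^p)$.

All derivatives of the Gaussian density are integrable. After $p$ integrations by parts, the conditional expectation is $O(\Xi^{A-p/4}(\log\Xi)^p)$, and $p$ is arbitrary. $\square$

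## 4. Proofs of Theorems 2.3 and 2.4

Both proofs use sums over closed orbits. Define nonrandom positive weights by
$$w_\gamma=\frac{e^{\mu_\gamma(V)}}{m_\gamma|\det(I-\mathcal P_\gamma)|}\quad\text{for Theorem 2.3},\qquad w_\gamma=\frac1{m_\gamma}\quad\text{for Theorem 2.4}.$$
In the second case we take $V=J$, so that $\sigma(\tau)=h_{\rm top}/2$.

In both cases, $m_\gamma w_\gamma$ is comparable to $e^{\mu_\gamma(V-J)}$, and $1\le m_\gamma\le C\ell_\gamma$. By Fact C(3) and (2.3),
$$\sum_\gamma w_\gamma^2e^{-2sT_\gamma}\quad\text{converges for }s>\sigma(\tau)\text{ and diverges for }s<\sigma(\tau).\tag{4.1}$$
For an integer $T\ge2$, put
$$Z_T(\xi)=\sum_\gamma w_\gamma\,\theta(T_\gamma-T)\,e^{-i\xi T_\gamma}.$$
The next proposition says that $Z_T$ is often as large as the squared weights predict. Its proof is given at the end of the section.

**Proposition 4.1.** *Almost surely, for every integer $K\ge1$ and every $\eta>0$, there are infinitely many $T$ with the following property. With $\Xi=e^{T/K}$, the set*
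$$\big\{\xi\in[0,\Xi]:\ |Z_T(\xi)|\ge e^{(\sigma(\tau)-\eta)T}\big\}$$
*has Lebesgue measure at least $e^{-9\eta T}\Xi$.*

### 4.1. Proof of Theorem 2.3

Fix $\tau$ satisfying Theorem 2.1 and Proposition 4.1, and write $\sigma=\sigma(\tau)$. Let $\varepsilon>0$ and $\kappa\in(0,1/2)$. Let $\mathcal R$ be the set of resonances with $\operatorname{Re}s>\sigma-\varepsilon$. Their real parts are bounded above by some $B$.

Choose $a>0$ with $1-a\le\sigma-\varepsilon$, and let $q$ be given by Fact B. Then choose $K>2q/\varepsilon$, and $\eta\in(0,\varepsilon/2)$ with $9\eta K\le\kappa$.

For $\xi\in[0,\Xi]$, apply (2.4) to
$$f(t)=t^{-1}\theta(t-T)e^{-i\xi t}.$$
The left-hand side is $Z_T(\xi)$, and $\|f\|_{C^q}\le C\Xi^q$. Integrating by parts $q$ times, we see that the resonances outside $\mathcal R$ contribute $O(e^{(\sigma-\varepsilon)T}\Xi^q)$ in total. The remainder in (2.4) obeys the same bound.

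Suppose that $\xi$ is at distance at least $\Xi^\kappa$ from the imaginary part of every element of $\mathcal R$. For every $p$, each $s\in\mathcal R$ contributes $O(e^{BT}|\operatorname{Im}s-\xi|^{-p})$. The counting function of $\mathcal R$ grows polynomially, and $e^T=\Xi^K$. So the total contribution of $\mathcal R$ is $O(\Xi^{-\infty})$. For such $\xi$ and large $T$, we conclude that
$$|Z_T(\xi)|\le Ce^{(\sigma-\varepsilon+q/K)T}<e^{(\sigma-\eta)T}.$$

The set in Proposition 4.1 is therefore covered by the intervals of radius $\Xi^\kappa$ centered at the points $\operatorname{Im}s$, $s\in\mathcal R$. For infinitely many $T$ its measure is at least $\Xi^{1-\kappa}$. For these $T$,
$$\#\{s\in\mathcal R:\ |\operatorname{Im}s|\le2\Xi\}\ge\tfrac12\Xi^{1-2\kappa}.$$
By Theorem 2.1, only finitely many elements of $\mathcal R$ satisfy $\operatorname{Re}s\ge\sigma+\varepsilon$. Since $\kappa$ is arbitrarily small, the theorem follows. $\square$

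### 4.2. Proof of Theorem 2.4

For $0\le k\le n-1$, let $n_k(s)$ be the multiplicity of $s$ as a resonance in the case of $k$-forms. Put
$$n(s)=(-1)^{\dim E^u}\sum_{k=0}^{n-1}(-1)^kn_k(s).$$
Since $E^u$ is orientable,
$$|\det(I-\mathcal P_\gamma)|=(-1)^{\dim E^u}\sum_{k=0}^{n-1}(-1)^k\operatorname{tr}\Lambda^k\mathcal P_\gamma.\tag{4.2}$$
The resulting factorization of $\zeta_\tau$ [15, 10] shows that its zeros and poles are exactly the points where $n(s)\ne0$.

(1) Apply Theorem 2.1 to the $k$-forms for each $k$, with $V=J$.

(2) For $k$-forms, $\operatorname{tr}\mathcal M_\gamma=\operatorname{tr}\Lambda^k\mathcal P_\gamma$. By (4.2), the alternating sum of the formulas (2.4) reads
$$\sum_\gamma\frac{T_\gamma}{m_\gamma}f(T_\gamma)=\sum_{\operatorname{Re}s>-a}n(s)\int f(t)e^{st}dt+O\big(e^{(1-a)T}\|f\|_{C^q}\big),$$
where the sum now runs over distinct points $s$. Also $\sum_{\operatorname{Re}s>-a}|n(s)|(1+|s|)^{-q}<\infty$. The argument of Section 4.1 applies to this formula, with $w_\gamma=1/m_\gamma$, and with $\mathcal R$ the set of zeros and poles in $\operatorname{Re}s>h_{\rm top}/2-\varepsilon$. $\square$

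### 4.3. Proof of Proposition 4.1

We average over frequencies against a weight whose Fourier transform is nonnegative, a device used by Jakobson and Naud [18]. Here we remove the low frequencies from the average, and use positivity only for close pairs of orbits. Put
$$\operatorname{Av}f=\frac2\Xi\int_{\rho\Xi}^{\Xi}\Big(1-\frac\xi\Xi\Big)f(\xi)\,d\xi.$$
Then $\operatorname{Av}1\le1$. For $f(\xi)=\cos\xi y$, the same integral over $[0,\Xi]$ is a Fejér kernel, which is nonnegative and equals $1$ at $y=0$. Hence
$$\operatorname{Av}(\cos\xi y)\ge\mathbf 1_{\{y=0\}}-2\rho\qquad(y\in\mathbb R).\tag{4.3}$$

Fix $K$ and a cell. Consider the nonrandom objects
$$\Gamma_T=\{\gamma:\ |\mu_\gamma(\bar\tau)-T|\le1+\varepsilon\ell_\gamma\},\qquad W_T=\sum_{\gamma\in\Gamma_T}w_\gamma^2.$$
If $\Psi\ne0$, only orbits in $\Gamma_T$ contribute to $Z_T$. They satisfy $\ell_\gamma\le2(T+1)/\min\bar\tau$. So they are admissible for a suitable $A$, and $\#\Gamma_T\le\Xi^C$. In particular,
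$$\Big(\sum_{\gamma\in\Gamma_T}w_\gamma\Big)^4\le\Xi^{2C}W_T^2.\tag{4.4}$$

From now on, all orbits belong to $\Gamma_T$. Put
$$b_\gamma=w_\gamma\theta(T_\gamma-T),\qquad D_T=\sum_\gamma b_\gamma^2,\qquad Y_T=\operatorname{Av}\sum_{\gamma,\gamma'\text{ far}}b_\gamma b_{\gamma'}e^{-i\xi(T_\gamma-T_{\gamma'})}.$$
The variable $Y_T$ is real, by symmetry.

*Close pairs.* By Lemma 3.1(2), $\sum_{\gamma,\gamma'\text{ close}}b_\gamma b_{\gamma'}\le\mathcal ND_T$. With (4.3), this gives
$$\operatorname{Av}|Z_T|^2\ge(1-2\rho\mathcal N)D_T+Y_T\qquad\text{on }\{\Psi\ne0\}.\tag{4.5}$$

*Moments of order four.* We claim that
$$\mathbb E\big[\Psi\operatorname{Av}|Z_T|^4\big]\le C\mathcal N^2W_T^2,\qquad\mathbb E\big[\Psi Y_T^2\big]\le C\,\Xi^{-1/2}\mathcal N^2W_T^2.\tag{4.6}$$
Both quantities expand into sums over quadruples $(\gamma_1,\dots,\gamma_4)$. Each quadruple has weight $\prod_iw_{\gamma_i}$, multiplied by an average of
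$$E(\xi,\xi')=\mathbb E\Big[\Psi\prod_{i=1}^4\theta(T_{\gamma_i}-T)\,e^{-i\nu(\tau)}\Big],\qquad\nu=\xi(\mu_{\gamma_1}-\mu_{\gamma_2})+\xi'(\mu_{\gamma_3}-\mu_{\gamma_4}),$$
where $\xi,\xi'\in[\rho\Xi,\Xi]$. For the first quantity, $\xi'=\xi$. For the second, $\xi$ and $\xi'$ are averaged separately, and $\gamma_1,\gamma_2$ are far.

If $\gamma_1\cup\gamma_3$ and $\gamma_2\cup\gamma_4$ are far, then $E(\xi,\xi')=O(\Xi^{-\infty})$ by Lemmas 3.2 and 3.3. By (4.4), these quadruples contribute $O(\Xi^{-\infty})W_T^2$.

Consider the remaining quadruples. By Lemma 3.1(2), each pair $(\gamma_1,\gamma_3)$ occurs with at most $\mathcal N^2$ pairs $(\gamma_2,\gamma_4)$, and conversely. Since
$$2\prod_iw_{\gamma_i}\le(w_{\gamma_1}w_{\gamma_3})^2+(w_{\gamma_2}w_{\gamma_4})^2,$$
their total weight is at most $\mathcal N^2W_T^2$. As $|E|\le1$, the first bound in (4.6) follows.

For the second bound, apply Lemma 3.2 to $\Xi(\mu_{\gamma_1}-\mu_{\gamma_2})$. It provides $j$ with
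$$c_j|(\mu_{\gamma_1}-\mu_{\gamma_2})(e_j)|\ge\Xi^{-1/4}.$$
For fixed $\xi'$, we therefore have $c_j|\nu(e_j)|\ge\Xi^{1/4}$ for all $\xi$ outside an interval of length at most $2\Xi^{1/2}$. By Lemma 3.3, the average of $|E(\xi,\xi')|$ is $O(\Xi^{-1/2})$. This proves (4.6).

By Markov's inequality and the Borel–Cantelli lemma, almost surely on $\{\Psi=1\}$, for all large $T$,
$$\operatorname{Av}|Z_T|^4\le T^2\mathcal N^2W_T^2,\qquad|Y_T|\le\Xi^{-1/8}W_T.\tag{4.7}$$
By countability, this holds simultaneously for all $K$ and all cells.

*Conclusion.* Fix a positive $\tau$ with this property, and write $\sigma=\sigma(\tau)$. Fix $K$ and $\eta$. The statement becomes stronger as $\eta$ decreases, so we may assume that $\eta<1/(32K)$.

Choose a cell with $\Psi=1$ and $\varepsilon$ small. Every $\gamma\in\Gamma_T$ satisfies
$$|T_\gamma-T|\le1+2\varepsilon\ell_\gamma\le1+C\varepsilon T,$$
where $C$ depends only on $\tau$. If $\varepsilon$ is small enough, the convergence in (4.1) at $s=\sigma+\eta$ gives
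$$W_T\le e^{(2\sigma+3\eta)T}\qquad\text{for all large }T.$$
On the other hand, $D_T\ge\sum_{|T_\gamma-T|\le1/2}w_\gamma^2$. So the divergence in (4.1) gives
$$D_T\ge e^{(2\sigma-\eta)T}\qquad\text{for infinitely many }T.$$

Take such a $T$, large. Since $4\eta<1/(8K)$, we have $\Xi^{-1/8}W_T=o(D_T)$. Thus (4.5) and (4.7) yield $\operatorname{Av}|Z_T|^2\ge D_T/2$.

Let $\mathcal E$ be the set of $\xi\in[\rho\Xi,\Xi]$ with $|Z_T(\xi)|^2\ge D_T/4$. Then $\operatorname{Av}(|Z_T|^2\mathbf 1_{\mathcal E})\ge D_T/4$. The Cauchy–Schwarz inequality and (4.7) give
$$\frac{2|\mathcal E|}{\Xi}\ge\operatorname{Av}\mathbf 1_{\mathcal E}\ge\frac{D_T^2}{16T^2\mathcal N^2W_T^2}\ge\frac{e^{-8\eta T}}{16T^2\mathcal N^2}.$$
Since $\mathcal N=e^{o(T)}$, we obtain $|\mathcal E|\ge e^{-9\eta T}\Xi$. Finally, $|Z_T|\ge e^{(\sigma-\eta)T}$ on $\mathcal E$. $\square$
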